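\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PlGH}{\operatorname{Pl\text{-}GH}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\HH}{\mathcal H}
\newcommand{\T}{{\sf T}}
\newcommand{\rev}{{\rm rev}}

\title{A Dichotomy for Planar Graph Homomorphisms\\ with Real Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every real symmetric matrix $M$ with algebraic entries, the planar graph homomorphism problem $\PlGH(M)$ is either P-time computable or \#P-hard. There is no restriction on the order, the rank or the signs of $M$. Such a dichotomy was recently obtained for nonnegative matrices. Negative entries bring in Hadamard matrices, on which thickening and stretching have no effect. We show that unless the problem is \#P-hard, each component of $M$ is, after proportional rows are merged, a tensor product of Ising matrices and one Hadamard matrix of a restricted kind. The main step is an algorithm for Hadamard matrices that have only finitely many planar edge gadgets up to scalars. It builds a crossing inside the plane and uses the Doplicher--Roberts theorem to exchange the planar problem for an ordinary tensor network, which we then contract in polynomial time.
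\end{abstract}

\tableofcontents

\section{Introduction}

A symmetric $q\times q$ matrix $M$ assigns to each multigraph $G=(V,E)$ the partition function
\[
Z_M(G)=\sum_{\xi:V\to[q]}\ \prod_{uv\in E}M_{\xi(u)\xi(v)} .
\]
For an adjacency matrix this is a number of graph homomorphisms. On unrestricted inputs its complexity was classified in stages: for $0$--$1$ matrices \cite{DG}, nonnegative matrices \cite{BG}, real matrices \cite{GGJT} and complex matrices \cite{CCL}. We write $\PlGH(M)$ for the problem of computing $Z_M(G)$ on planar inputs.

Planarity admits new algorithms, notably the FKT algorithm \cite{Kas,TF} and Valiant's holographic algorithms \cite{Val}. It also forbids most of the gadgets used in hardness proofs. Cai and Maran classified real matrices of order three \cite{CM3} and nonnegative matrices of order four and full rank \cite{CM4}. Cai, Maran and Young \cite{CMY} treated nonnegative matrices whose diagonal entries can be separated by planar gadgets, and showed that quantum automorphisms obstruct such a separation. Cai, Maran and Tang \cite{CMT} passed this obstruction for several families by studying multiplicative relations among eigenvalues. Cai and Tang \cite{CT} and, independently, Liu and Meng \cite{LM} then classified all nonnegative matrices. We remove the sign restriction.

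\begin{theorem}\label{main}
For every real symmetric matrix $M$ with algebraic entries, $\PlGH(M)$ is either P-time computable or \#P-hard.
\end{theorem}

This is the planar counterpart of the theorem of Goldberg, Grohe, Jerrum and Thurley \cite{GGJT}. The tractable matrices are described in Theorem~\ref{class}.

The difficulty is concentrated in Hadamard matrices. If $H$ is Hadamard of order $n$, its entrywise square is the all-ones matrix and $HH^\T=nI$. Thickening and stretching therefore produce nothing to interpolate. On general graphs, \cite{GGJT} uses nonplanar gadgets to show that a tractable $H$ comes from a quadratic form over $\mathbb F_2$. This conclusion is false in the plane. For example, every Hadamard matrix is easy on planar graphs that are bipartite and Eulerian (compare \cite{ChM,Gro}). So the planar classification needs algorithms that work without a formula for $H$.

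Our first result (Section~\ref{sec:hard}) isolates the Hadamard matrix. We study available matrices close to the identity and show that they can only connect rows that are related in one of three ways. Two of the three give Ising factors. The third simulates a nonplanar Ising model inside a planar grid and is \#P-hard. When vertices of odd degree contribute, we further show that the remaining Hadamard matrix has finitely many edge gadgets up to scalars.

Our second and main result (Section~\ref{sec:had}) is that this finiteness yields a P-time algorithm. We find a gadget that behaves as a crossing of two strings. A string cannot in general be pulled across other gadgets, but a suitable part of a bundle of strings can, and any input can be rewritten to use only such bundles. The gadgets then form a symmetric tensor category. The Doplicher--Roberts theorem \cite{DR} realizes this category on a new domain, where the crossing is the ordinary exchange of two wires. Quantum symmetry is thus removed by a change of domain, and never has to be broken by a gadget. The resulting nonplanar networks are contracted by the algorithm of Section~\ref{sec:tensor}.

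We use the nonnegative dichotomy as a black box. Lemma~\ref{rigid} follows the entrywise logarithms of \cite{CT} and the maximality arguments of \cite{LM}. The diagrams of Section~\ref{sec:had}, and the idea of passing a string across a box by means of a Hadamard matrix, come from Jones's planar algebras \cite{Jon}. Lemma~\ref{labels} adapts the variable elimination of Cai and Chen \cite{CC}. The term \emph{finite type} is taken from Whistler \cite{Whi}. A dichotomy for nonplanar Holant problems on every finite domain has recently appeared \cite{Hol}. We do not use it, and Section~\ref{sec:tensor} serves here only as a tool.

The matrix $M$ is fixed throughout, and all computation takes place in a fixed number field. The algorithms use a finite amount of data depending on $M$. We do not claim that this data can be computed from $M$, or that the tractability criterion is decidable.

\section{Preliminaries}

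We write $A\circ B$ for the entrywise product, $A^{\circ t}$ for an entrywise power, $|A|$ for the entrywise absolute value, and $J$ for an all-ones matrix. A \emph{Hadamard matrix} is a square $\pm1$ matrix with orthogonal rows, and $H_2=\left[\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right]$. An operator is \emph{flat} if its nonzero singular values are all equal. A vector is flat if its nonzero entries have equal modulus.

Let $R$ and $C$ be finite sets, called \emph{sorts}. In the \emph{one-sorted} case they are the same set and are not distinguished. A one-sorted family can always be read as a two-sorted one. A \emph{signature} is a real algebraic vector or matrix, each index of which ranges over a sort and is declared \emph{even} or \emph{odd}. A signature is called even or odd if all its indices are.

A \emph{network} is a plane multigraph with a sort at each vertex, a matrix on each edge and any number of vectors at each vertex. We require that \emph{every vertex meet an even number of odd indices}. Its value is the sum, over all labelings of the vertices, of the product of the selected entries. Negating all entries in which an odd index takes a given label changes no value; we call this \emph{switching}. A \emph{gadget} has in addition a cyclic sequence of terminals on its outer face, which are not summed. Each terminal has a parity, counted in the rule above, and one vertex may serve as several terminals. Scalar multiples of gadgets also count as gadgets.

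\subsection{Thickening and Stretching}

Call a set of signatures \emph{soft} if none of its finite subsets has a \#P-hard network evaluation problem.

\begin{lemma}\label{interp}
A soft set containing $A$ stays soft when we add a gadget with one or two terminals, or any of the following, where $t$ is rational and zero entries stay zero:
\begin{enumerate}
\item[(a)] the even signature $|A|^{\circ t}$; the signature $\operatorname{sgn}(A)\circ|A|^{\circ t}$; the signature obtained from $A$ by keeping only its entries of largest modulus;
\item[(b)] the power $A^t$, taken on the range of $A$, if $A$ is positive semidefinite and its two indices have the same sort and parity.
\end{enumerate}
\end{lemma}
\begin{proof}
This is standard interpolation; see \cite{CMT,LM}. Replace every occurrence of the new signature by $j$ parallel copies of $A$, with $j$ of the required parity, or in (b) by a path of $j$ copies. The value is $\sum_\lambda c_\lambda\lambda^j$, where $\lambda$ runs over polynomially many products of moduli of entries, or of eigenvalues. A Vandermonde system gives the $c_\lambda$, and they determine the required value.
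\end{proof}

An \emph{ensemble} is a soft set closed under these operations. Its members are \emph{available}. Every soft set generates an ensemble.

\subsection{Smaller Domains}

Fixing the label of \emph{one} vertex does not make evaluation harder (cf.\ \cite{CCL,LM}). Indeed, a network with a marked vertex is a gadget $f$ with one even terminal. On the span of all such gadgets, the functional $f\mapsto f(r)$ is a fixed linear combination of functionals $f\mapsto\langle f,g\rangle$ with $g$ a gadget. We call this \emph{rooting}.

\begin{lemma}\label{smaller}
Each of the following generates an ensemble from a given one.
\begin{enumerate}
\item[(a)] Restrict one sort to the support of an available vector. In this case every new signature, extended by zeros, is available in the old ensemble.
\item[(b)] Restrict an available $R\times C$ matrix $N$, and the available vectors, to one connected component of the support of $N$.
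\item[(c)] If the support of an available even $C\times C$ matrix is an equivalence relation, restrict $C$ to one class and discard all $R\times R$ matrices.
\item[(d)] Let $N$ be an available odd $R\times C$ matrix whose rows have equal nonzero norms, and likewise its columns. Call two rows, or two columns, \emph{twins} if they agree up to sign. Average every signature over twin classes, using these signs at odd indices.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), put the indicator of the support at every vertex. Part (b) follows by rooting. For (c), join consecutive neighbors of each $R$-vertex, and the two ends of each $C\times C$ edge, by the equivalence relation. This is planar and forces all $C$-vertices of a connected network into one class. Then use rooting. For (d), the entries of largest modulus in $NN^\T$ give the signed twin relation. Hence the signed and unsigned averaging operators and the vector of class sizes are available. Average every index, and divide by the class size at every vertex.
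\end{proof}

We call (d) the \emph{twin quotient}.

\subsection{Hardness Source}

Put $W(\rho)=\left[\begin{smallmatrix}1&\rho\\\rho&1\end{smallmatrix}\right]$. An \emph{Ising tensor} is a possibly empty product $T=\bigotimes_i W(\rho_i)$ with $\rho_i>0$ and $\rho_i\ne1$.

\begin{theorem}[{\cite[Theorem 1.1]{LM}}, \cite{CT}]\label{nonneg}
Let $N$ be symmetric, nonnegative and algebraic. Then $\PlGH(N)$ is \#P-hard unless every connected component of $N$ is, after relabeling, $[0]$, $aa^\T\otimes T$ or $\left[\begin{smallmatrix}0&ab^\T\\ba^\T&0\end{smallmatrix}\right]\otimes T$, with positive vectors $a,b$ and an Ising tensor $T$.
\end{theorem}

We also use the theorem of Bulatov and Grohe \cite{BG} that $Z_N$ is \#P-hard on general graphs when $N$ is symmetric, entrywise positive and of rank at least two. Subdividing every edge shows that it is then hard on bipartite graphs.

A \emph{kernel} is an even matrix
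\[
K(r,c)=\exp\Big(\sum_{i=1}^d\theta_i\,\sigma_i(r)\tau_i(c)\Big),\qquad\theta_i\neq0,
\]
where $\sigma=(\sigma_i)$ and $\tau=(\tau_i)$ map the two index sets onto $\{\pm1\}^d$ with fibers of equal size. By Theorem~\ref{nonneg}, every available positive matrix has the form $a(r)K(r,c)b(c)$. Here $a$ takes the same multiset of values on each fiber of $\sigma$, and $b$ on each fiber of $\tau$. The vectors $a,b$ are multiples of the row and column sums, so $a$, $b$ and $K$ are available. For a given pair of sorts, a kernel is \emph{maximal} if it is available and $d$ is as large as possible.

If $N_t\to N_0$ along a sequence, a \emph{tangent} is a limit of $(N_t-N_0)/\varepsilon_t$ with $\varepsilon_t>0$.

\begin{lemma}\label{rigid}
Let $K$ be a maximal kernel. If $N$ is available, has the same sorts and has no zero entry, then $\log|N|$ has the form
\begin{equation}\label{form}
\alpha(r)+\beta(c)+\sum_i\theta_i'\,\sigma_i(r)\tau_i(c),
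\end{equation}
with $e^\alpha$ and $e^\beta$ available. The pairs $(\sigma_i,\tau_i)$ of any available kernel are, up to signs, among those of $K$. If available matrices tend to $N_0$ with tangent $\dot N$, and $N_0$ has no zero entry, then the entrywise quotient $\dot N/N_0$ has the form \eqref{form}. Its part $\alpha$, or $\beta$, is constant if all available positive vectors on that sort are constant.
\end{lemma}
\begin{proof}
Subtract row and column means from the entrywise logarithm of $K\circ|N|^{\circ t}$. For small rational $t$ the result has rank at least $d$. By maximality it equals $\sum_{i\le d}\theta_i''\sigma_i''\otimes\tau_i''$ for the coordinates of some kernel. There are finitely many choices of coordinates, so one choice serves for two values of $t$. The centered logarithms of both $K$ and $|N|$ then lie in the span of these $\sigma_i''\otimes\tau_i''$. The only $\pm1$ vectors in the span of the $\sigma_i$ are the $\pm\sigma_i$, and likewise for $\tau$. So the two systems of pairs agree up to order and signs. The same observation applies to any available kernel. The claim on tangents holds because \eqref{form} defines a linear space.
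\end{proof}

\section{Hardness Criteria}\label{sec:hard}

In this section we determine what an ensemble can contain. We split off the Ising factors (Theorem~\ref{structure}) and then bound the number of available matrices (Theorem~\ref{finite}).

Call an ensemble \emph{reduced} if it contains an odd $R\times C$ matrix with no zero entry, no two proportional rows and no two proportional columns. In the one-sorted case we require this matrix to be symmetric. Let $S$ be its sign matrix and $K$ a maximal $R\times C$ kernel, and put
\[
M=S\circ K,\qquad p_i(r,c)=\sigma_i(r)\tau_i(c).
\]
By Lemma~\ref{rigid}, $M$ also has no proportional rows or columns. Thus a row is determined by its value of $\sigma$ and its row of $S$ up to sign. We take $\theta_i>0$. In the one-sorted case we replace $K$ by a multiple of $KK^\T$, so that $\sigma_i=\tau_i$. The kernel underlying $K^\T K$ shows that $\tau_1,\dots,\tau_d$ extend to the column coordinates $\tau_1,\dots,\tau_D$ of a maximal $C\times C$ kernel.

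\subsection{Neighboring Rows}

\begin{lemma}\label{invertible}
$M$ is square and invertible.
\end{lemma}
\begin{proof}
Scale $G=MM^\T$ to have unit diagonal. Its other entries have modulus less than $1$. By Theorem~\ref{nonneg}, each component of $|G|$ is an Ising tensor with all $\rho_i<1$, so it is positive definite. We show that the signs $s(r,r')$ of $G$ can be switched away.

Identify a component with a cube. Let $N=G^{\circ j}$ with $j$ odd and large, and let $t(r,r')=|N(r,r')|$. Then
\[
N^2(r,r')=t(r,r')\Big(\sum_z s(r,z)s(z,r')+o(1)\Big),
\]
where $z$ runs over the $2^m$ points on geodesics from $r$ to $r'$, and $m$ is their distance. For $m=1$ the sum is $\pm2$. After normalization, $|N^2|$ has the form $J\otimes T$ with all $\rho_i<1$, and so it is supermultiplicative along paths. Hence $|N^2(r,r')|\ge(2^m-o(1))\,t(r,r')$. All terms of the sum therefore equal $s(r,r')$. This gives $s(r,r')=s(0,r)s(0,r')$, first for adjacent pairs and then for all pairs. So $G$ is positive definite. The same argument applies to $M^\T M$.
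\end{proof}

Call $r'\ne r$ a \emph{neighbor} of $r$ if some available nonnegative even $R\times R$ matrices $k_t\to I$ have a tangent $\kappa$ with $\kappa(r,r')>0$. If any available matrices $N_t\to I$ have a tangent $h$ with $h(r,r')\neq0$, then $|N_t|$ shows that $r'$ is a neighbor of $r$.

\begin{lemma}\label{neighbor}
A neighbor $r'$ of $r$ is of one of three types:
\begin{enumerate}
\item[(T)] $S(r',\cdot)=\pm S(r,\cdot)$, and $\sigma(r')$ differs from $\sigma(r)$ in exactly one coordinate $i$;
\item[(Y)] $S(r',\cdot)=\pm\tau_iS(r,\cdot)$, and $\sigma(r')$ differs from $\sigma(r)$ exactly in coordinate $i$;
\item[(Z)] $S(r',\cdot)=\pm\tau_iS(r,\cdot)$ for some $i\le D$, and $\sigma(r')=\sigma(r)$.
\end{enumerate}
In each case $M(r',\cdot)/M(r,\cdot)$ is a nonconstant affine function of $\tau_i$. For each $i$, the row $r$ has at most one neighbor in this \emph{direction} $i$.
\end{lemma}
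\begin{proof}
Let $N$ be $S$ or $M$, and put $u_{rr'}(c)=N(r',c)/N(r,c)$. The matrix
\[
\Gamma_t(c,c')=\sum_{r,r'}k_t(r,r')\,u_{rr'}(c)\,u_{rr'}(c')
\]
is a gadget: a four-cycle $c,r,c',r'$ with the chord $rr'$. It tends to $|R|J$ with tangent $\sum\kappa(r,r')\,u_{rr'}\otimes u_{rr'}$. After centering, this tangent is a sum of positive semidefinite terms. By Lemma~\ref{rigid} its range lies in the span of $\tau_1,\dots,\tau_D$. So $u_{rr'}$ is an affine function of the $\tau_i$ whenever $\kappa(r,r')>0$.

For $N=S$ this says that $\epsilon=S(r',\cdot)S(r,\cdot)$ is $\pm1$ or $\pm\tau_l$. For $N=M$ the ratio is
\begin{equation}\label{ratio}
\epsilon\prod_{i:\ \sigma_i(r')\ne\sigma_i(r)}\big(\cosh2\theta_i-\sinh 2\theta_i\cdot p_i(r,\cdot)\big).
\end{equation}
It is affine and nonconstant only in the three listed cases. Two neighbors in one direction would give three dependent rows, contrary to Lemma~\ref{invertible}.
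\end{proof}

\begin{corollary}\label{hadamard}
An available odd $\pm1$ matrix $S$ without twin rows or twin columns is Hadamard.
\end{corollary}
\begin{proof}
Suppose that an off-diagonal entry of $SS^\T$ is nonzero, and take one of largest modulus, at $(r,r')$. High even entrywise powers of $SS^\T$ make $r'$ a neighbor of $r$. Then the entry is $\pm\sum_c\tau_l(c)=0$, a contradiction. The same holds for columns.
\end{proof}

\subsection{Grid Criterion}

A \emph{star} is a $C$-vertex joined by $H$ to four $R$-vertices. If $H$ is Hadamard of order $n$ and two opposite terminals are fixed, then $1/n$ times the star is an orthogonal matrix between the other two. A \emph{grid} has $R$-vertices $(i,j)$ with $0\le i\le m$ and $0\le j\le m'$, and a star in each cell. Up to a power of $n$, it is an orthogonal matrix from the labels on its left and bottom sides to those on its top and right sides. The corners $(0,m')$ and $(m,0)$ are shared by input and output.

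\begin{lemma}\label{grid}
Let $H$ be an available odd Hadamard matrix. Let $\tau_1,\dots,\tau_e$, with $e\ge1$, be sign functions on $C$ no nonempty product of which is constant. Suppose that multiplying a row of $H$ by any $\tau_l$ gives a row of $H$, up to sign. Let all $\theta_l$ be nonzero.
\begin{enumerate}
\item[(a)] The even vector $\exp(\sum\theta_l\tau_l)$ is not available.
\item[(b)] Suppose that $\sigma_1,\dots,\sigma_e$ on $R$ have the same property for columns. Suppose also that the induced permutations of $R$ fix every $\sigma_l$, and those of $C$ fix every $\tau_l$. Then the even matrix $\exp(\sum\theta_l\sigma_l\tau_l)$ is not available.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $\mathbb Z_2^e$ acts freely on $R$, with $H(gr,\cdot)=\pm\tau^gH(r,\cdot)$, where $\tau^g=\prod\tau_l^{g_l}$. Expand the weight as $\sum_g\omega(g)\tau^g$ in (a), and as $\sum_g\omega(g)\sigma^g\tau^g$ in (b).

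Glue a front and a back copy of the grid along their boundary. This is a planar network with even degrees, and its value $Z_0$ is a known power of $n$. Let $B$ be any bipartite graph on $[m]\sqcup[m']$. For each edge $ij$ of $B$, consider the front cell with upper right corner $(i,j)$. In (a), put the weight on its center. In (b), put it between its center and $(i,j)$.

Fix one term $g_{ij}$ of each expansion, with $g_{ij}=0$ on non-edges, and let $G_{ij}=\sum_{i'\le i,\,j'\le j}g_{i'j'}$. In the front copy, replace the label $r$ at $(i,j)$ by $G_{ij}r$. This cancels all the factors $\tau^{g_{ij}}$. It creates no sign at a vertex of even degree in that copy. In (b), also act by $G_{i-1,j-1}$ on the center of the cell with corner $(i,j)$. This cancels the factors $\sigma^{g_{ij}}$ except on the top and right sides. It cancels those as well if $G$ vanishes on these sides.

By orthogonality, the term now equals the trace of a signed permutation matrix, which acts by $G$ on the labels of the top and right sides. The action is free, so the term is $0$ unless $G$ vanishes there, and then it is $Z_0$. The condition says that all row and column sums of $(g_{ij})$ are zero. By Fourier inversion the value of the network is
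\[
Z_0\,2^{-e(m+m')}\sum_{\varphi_i,\psi_j\in\{\pm1\}^e}\ \prod_{ij\in B}\exp\Big(\sum_l\theta_l\varphi_{il}\psi_{jl}\Big).
\]
This is the partition function on $B$ of a positive matrix of rank $2^e$, and it is \#P-hard.
\end{proof}

\subsection{Ising Factors}

\begin{lemma}\label{vectors}
In a reduced ensemble every available vector is flat.
\end{lemma}
\begin{proof}
Let $b$ be an available vector on $C$. Restrict $C$ to its support, normalize $|M|$ to a kernel and take the twin quotient. No columns are merged. So we may assume that $b$ is positive and even.

The matrices $M\operatorname{diag}(b^{\circ t})M^{-1}$ are available, since $M^{-1}=M^\T(MM^\T)^{-1}$. They tend to $I$ with a tangent $h$ satisfying
\[
\log b=\sum_{r'}h(r,r')\,M(r',\cdot)/M(r,\cdot)\qquad\text{for every }r.
\]
By Lemma~\ref{neighbor}, $\log b=\beta_0+\sum_{l\in L}\beta_l\tau_l$ with all $\beta_l\neq0$, and every row has a neighbor in every direction $l\in L$.

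Proportional rows of the positive matrix $K\operatorname{diag}(b)K^\T$ are equal. By Theorem~\ref{nonneg} it therefore has constant row sums. So $Kb$ is constant, and $L$ contains no $l\le d$. All these neighbors are thus of type (Z). In particular $\tau_l$, for $l\in L$, takes equal values on twin columns of $S$. The twin quotient of $S$ is Hadamard by Corollary~\ref{hadamard}, and $b$ descends to it. Lemma~\ref{grid}(a) gives $L=\emptyset$.
\end{proof}

\begin{theorem}\label{structure}
In a reduced ensemble, after switching, we can write $R=R_0\times\{\pm1\}^d$ and $C=C_0\times\{\pm1\}^d$, with $\sigma$ and $\tau$ the projections, so that
\[
S=H\otimes S_1\otimes\dots\otimes S_d,\qquad S_i\in\{J,H_2\},
\]
and $H$ is Hadamard. Every available odd vector has the form $w_0\otimes\chi$, where $\chi$ is a product of coordinates. If some $S_i=H_2$, every available odd vector is zero. In the one-sorted case the two decompositions coincide.
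\end{theorem}
\begin{proof}
\emph{Each coordinate has a type.} The matrices $N_t=(S\circ K^{\circ(1+t)})M^{-1}$ tend to $I$ with a tangent $h$ satisfying $hM=M\circ\sum\theta_ip_i$. By Lemma~\ref{neighbor}, each row $r$ has a unique neighbor $F_ir$ in each direction $i\le d$, and $h(r,\cdot)$ is supported on these and $r$. By \eqref{ratio}, $|h(r,F_ir)|$ equals $\theta_i/\sinh2\theta_i$, $\theta_i/\cosh2\theta_i$ or $\theta_i$, for types (T), (Y), (Z) respectively. The coefficient of $p_i(r,\cdot)$ in row $r$ of $hS/S$ is then $0$, $\theta_i/\cosh2\theta_i$ or $\theta_i$. Since $hS$ is a tangent of $N_tS$, Lemmas~\ref{rigid} and~\ref{vectors} show that this coefficient does not depend on $r$. So the type depends only on $i$.

The $F_i$ are commuting involutions, because a row is determined by $\sigma$ and its row of $S$ up to sign. The columns have involutions $F_i'$ in the same way, and the two types of $i$ agree. Indeed, if $F_i$ has type (T), then $r$ and $F_ir$ are twins in $S$ with opposite values of $\sigma_i$. This is impossible if $S(\cdot,F_i'c)=\pm\sigma_iS(\cdot,c)$. If neither type is (T), computing $S(F_ir,F_i'c)$ in two ways shows that $F_i$ changes $\sigma_i$ exactly when $F_i'$ changes $\tau_i$.

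\emph{The decomposition.} Let $R_0$ and $C_0$ be the sets on which all coordinates of types (T) and (Y) equal $+1$. The involutions of these types give the product structure. Switch the rows and columns outside $R_0$ and $C_0$ so that the signs in (T) and (Y) are $+$. Then $S=S_0\otimes\bigotimes S_i$, with $S_i=J$ for type (T) and $S_i=H_2$ for type (Y). Twin rows of $S$ agree in every coordinate not of type (T), as one sees from the columns $c$ and $F_i'c$. So the twin quotient of $S$ just removes the factors $J$. By Corollary~\ref{hadamard}, $S_0$ is Hadamard.

\emph{Type (Z) does not occur.} For $i$ of type (Z), we have $S_0\circ p_i=A_iS_0$ for a signed permutation matrix $A_i$. The $A_i$ are symmetric, commute with each other, and commute with multiplication by the $\sigma_l$. So the factor of $M$ on $R_0\times C_0$ is $\prod_i(\cosh\theta_i+\sinh\theta_i\,A_i)S_0$. On each $2\times2$ factor, multiplying $S_i$ by the corresponding factor of $MM^\T$ only rescales it. Hence $|MM^\T S|$ is a multiple of $\exp(\sum2\theta_ip_i)$, with the sum over type (Z). It descends to the twin quotient of $S$. By Lemma~\ref{grid}(b) the sum is empty. Put $H=S_0$.

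\emph{Odd vectors.} Let $w\ne0$ be an available odd vector on $R$, scaled so that $|w|=1$ on its support $R'$. The matrices $k_t=|N_t|$ have a tangent $\kappa$ with $\kappa(r,F_ir)=\kappa_i>0$. Since $k_tw^{\circ2}$ is flat for small $t$, the set $R'$ is invariant under each $F_i$. Put $\epsilon_i(r)=w(r)w(F_ir)$. The triangle gadget
\[
w(r)\sum_{r'}k_t(r,r')\,w(r')\,M(r',c)/M(r,c)\qquad(r\in R',\ c\in C)
\]
tends to $J$. By \eqref{ratio}, the coefficient of $\tau_i$ in its tangent is a nonzero constant times $\epsilon_i(r)\sigma_i(r)$ for type (T), and times $\epsilon_i(r)$ for type (Y). Apply Lemma~\ref{rigid} in the ensemble restricted to $R'$, where $K$ is still a kernel and positive vectors on $C$ are still constant. It shows that this coefficient is a multiple of $\sigma_i(r)$. For type (T), $\epsilon_i$ is therefore constant. For type (Y) we have a contradiction, since $F_i$ fixes $\epsilon_i$ and negates $\sigma_i$.
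\end{proof}

\subsection{Finiteness Criterion}

\begin{theorem}\label{finite}
An ensemble that contains an odd Hadamard matrix $H$ and a nonzero odd vector has finitely many available matrices up to scalars.
\end{theorem}
\begin{proof}
In any such ensemble $d=0$. Indeed, in Theorem~\ref{structure} a factor $J$ would give twin rows, and a factor $H_2$ is excluded by the odd vector. With Lemma~\ref{vectors} this gives:
\[
\text{every available $R\times C$ matrix without zero entries has constant modulus.}\tag{$*$}
\]
Let $A$ be available. The row and column sums of $B=A^{\circ2}$ are flat. So each component of $B$ is a multiple of $J\otimes T$, with the multiple determined by the common row sum. If every $T$ is trivial, there are finitely many possibilities for $A$ up to scalars. We suppose that some $T$ is not, and derive a contradiction.

Say that $k=BB^\T$ lives on $R$, and scale its nonzero row sums to $1$. For $t>0$ the matrix $k^t$ is nonnegative and positive semidefinite, and $\tr k^t$ is strictly decreasing in $t$. Let $h_c$ be the columns of $H$, and put
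\[
\Gamma(c,c')=\langle h_c\circ h_{c'},\,k^t(h_c\circ h_{c'})\rangle .
\]
This gadget is nonnegative and positive semidefinite. Its diagonal is a constant independent of $t$, and its row sums are $n\tr k^t$. Choose $t$ so that the ratio of the row sum to the diagonal is not an integer. Then \emph{every} component of $\Gamma$ has a nontrivial Ising factor.

Multiplying by $H$ if necessary, we have a nonzero odd vector $w$ on $C$. Choose a component $O$ of $\Gamma$ that meets $\supp w$. Since $\Gamma w^{\circ2}$ is flat, $\supp w$ meets all fibers of the Ising factor equally. Restrict $C$ to $O\cap\supp w$ by Lemma~\ref{smaller}, and take the twin quotient. We again have a Hadamard matrix $H$. Now $w$ has no zero entry, and up to scaling
\[
\Gamma^t=\sum_\chi\lambda_\chi^t\,\chi\chi^\T .
\]
Here $\chi$ runs over the products of at least one available set of coordinates, the empty product included, with $\lambda_1=1$ and $0<\lambda_\chi<1$ for $\chi\ne1$. There is at least one $\chi\neq1$.

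Let $v_\chi=H(\chi\circ w)$, which is nonzero, and let $R_1=\supp v_1$. The vector $\sum_\chi\lambda_\chi^tv_\chi^{\circ2}$ is a triangle gadget, so it is flat. Letting $t\to\infty$ shows that every $v_\chi$ is supported on $R_1$. Thus each $\chi\circ w$ is a combination of the rows in $R_1$. Hence each $\chi$ is constant on the twin classes of columns of $H$ restricted to $R_1$.

Restrict to $R_1$ and take the twin quotient. The result contains a Hadamard matrix and the odd vector $v_1$. It also contains $H\operatorname{diag}(w)\Gamma^t=\sum_\chi\lambda_\chi^tv_\chi\chi^\T$. For large $t$ this matrix has no zero entry and has constant sign along each row. By $(*)$ its rows are constant. So $v_\chi=0$ for $\chi\neq1$, a contradiction.
\end{proof}

\section{Tensor Systems of Finite Type}\label{sec:tensor}

In this section we prove the nonplanar algorithm to which the Hadamard case will be reduced. A \emph{tensor system} consists of finitely many complex Hilbert spaces of finite dimension, the \emph{wire types}, and a finite set of tensors with algebraic entries that is closed under conjugation. Each leg has a type $V$ or $\bar V$, and a wire joins a $V$-leg to a $\bar V$-leg. Here networks need not be planar. A gadget is a scalar multiple of a network with dangling wires, and bare wires are allowed. The system has \emph{finite type} if, for each list of legs, there are finitely many gadgets up to scalars.

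\begin{theorem}\label{tensor}
Closed networks over a tensor system of finite type can be evaluated in P-time.
\end{theorem}

We use three observations about such a system.
\begin{enumerate}
\item[(F1)] Every gadget $T$ is flat across every partition of its legs, since the powers of $T^*T$ are gadgets.
\item[(F2)] Finite type is preserved by adding a tensor $N$ for which $N\otimes\bar N$ is a gadget: if $X$ is a new gadget, then $X\otimes\bar X$ is an old one. It is also preserved by adding the range of a gadget projection as a wire type.
\item[(F3)] Let a gadget $\Lambda:\End V\to\End V'$ be unital, completely positive and preserve the normalized trace. By (F1), $\Lambda^*\Lambda$ is the orthogonal projection onto the subspace where $\Lambda$ is isometric. By the equality case of the Kadison--Schwarz inequality, this subspace is a $*$-subalgebra on which $\Lambda$ is multiplicative.
\end{enumerate}
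A \emph{gadget algebra} on a tensor product $V$ of wire types is a unital $*$-subalgebra of $\End V$ whose orthogonal projection is a gadget. The subalgebra in (F3) is an example.

\subsection{Classical Labels}

\begin{lemma}\label{blocks}
Let $\mathcal A$ be a gadget algebra with commutant $\mathcal A'=\bigoplus_i\End(\mathbb C^{b_i})\otimes1_{m_i}$. Then all $b_i$ are equal and all $m_i$ are equal. The commutant and the center of $\mathcal A$ are gadget algebras.
\end{lemma}
\begin{proof}
Let $e^i_{kl}$ be matrix units of $\mathcal A'$, and let $1_i$ be the unit of the $i$th summand. The projection onto $\mathcal A$ is $x\mapsto\sum b_i^{-1}e^i_{kl}xe^i_{lk}$. So $P=\sum b_i^{-1}e^i_{kl}\otimes e^i_{lk}$ is a gadget. Tracing out one factor gives $\sum(m_i/b_i)1_i$. Interleaving two copies gives
\[
\sum b_i^{-1}b_j^{-1}\,e^i_{kl}e^j_{pq}e^i_{lk}e^j_{qp}=\sum_i b_i^{-2}1_i .
\]
Both operators are flat, which proves the first claim. Then $P$, read as $x\mapsto\sum b_i^{-1}e^i_{kl}\tr(e^i_{lk}x)$, is a multiple of the projection onto $\mathcal A'$. Composing the two projections gives the center.
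\end{proof}

Let $P_x$, for $x\in D$, be the minimal projections of a commutative gadget algebra. They have equal rank. Regard the algebra as a wire type with basis $D$. The equality tensors on $D$ and the map $x\mapsto P_x$ are then gadgets. A gadget that uses the $P_x$ is obtained from an ordinary gadget by fixing the labels of $|D|$ extra legs. So adding the $P_x$ preserves finite type.

\begin{lemma}\label{labels}
Let $T$ range over a finite set of gadgets. Write $T=\sum_xT_x$ by inserting $1=\sum P_x$ at some of its legs or groups of legs. If closed networks of the $T_x$ and their conjugates can be evaluated in P-time, then so can closed networks of the $T$.
\end{lemma}
\begin{proof}
Call a gadget \emph{classical} if all its legs have type $D$. Copying its labels makes it a diagonal operator, so its nonzero entries have equal modulus. The same holds for its Gram matrix across any partition of its legs. Its nonzero rows are therefore pairwise parallel or orthogonal. Using $|f|^2$ in place of $f$, we see that the supports of classical gadgets are rectangular and are closed under primitive positive definitions. They therefore have a common Mal'tsev polymorphism $m$ \cite{DyR}.

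We recall the following from \cite{BD,DyR}. A subalgebra $Q$ of a product of Mal'tsev algebras of bounded size has a \emph{compact representation}, a generating set of linear size. From it one can test membership in P-time. One can also compute compact representations of projections onto initial coordinates, of products with a further factor, and of intersections with invariant constraints of bounded arity.

Suppose that $\sim$ is an $m$-invariant equivalence relation on $Q$ with boundedly many classes, and that we can test it. Closing the classes of the generators under $m$ finds every class, with a representative. Append the class as a last coordinate to the generators and representatives. This gives a compact representation of the graph of the class map. From then on we can find the class of any tuple without testing $\sim$, and we can impose invariant conditions on the class.

The network has value $\sum_xF(x)$, where $x=(x_1,\dots,x_N)$ lists the labels at its tensors. The function $F$ is a classical gadget that we can evaluate at any point.

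We first compute $\supp F$. Let $Q_t$ be the set of $(x_1,\dots,x_t)$ for which the open network formed by the first $t$ tensors is nonzero. It is the support of a classical gadget, namely the squared norm. Let $\rho(x)$ be the reduced density matrix of that open network on the legs joined to tensor $t+1$. The function $\tr\rho(x)\rho(x')$ is a nonnegative classical gadget that we can evaluate. So $\rho(x)$ and $\rho(x')$ are equal or orthogonal, and equality is a relation $\sim$ as above. Whether $(x,x_{t+1})\in Q_{t+1}$ depends only on $x_{t+1}$ and the class of $x$, and can be tested on representatives. This yields $Q_{t+1}$, and finally $Q_N=\supp F$.

Now let $F_N=F$ and $F_{t-1}(x)=\sum_yF_t(x,y)$. Suppose that we can evaluate $F_t$ and have a compact representation of its support. Parallelism of the nonzero rows $F_t(x,\cdot)$ is a relation $\sim$ as above. For each class $j$, compute from a representative a label $y_j$ and a scalar $\lambda_j$ such that $F_{t-1}(x)=\lambda_jF_t(x,y_j)$ on that class. Then an evaluation of $F_{t-1}$ costs \emph{one} evaluation of $F_t$ plus polynomial work. Its support is the union of the classes with $\lambda_j\neq0$, which is invariant. After $N$ steps we reach $F_0$. All intermediate values are network values or ratios of them, so they have polynomial size.
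\end{proof}

\subsection{Eliminating a Wire Type}

\begin{lemma}\label{paired}
Let $V$ be a wire type of the largest dimension $d\ge2$. Suppose that its only gadget algebras are $\mathbb C$ and $\End V$, and that no gadget algebra on $V\otimes\bar V$ is maximal abelian. Let leg $1$ of a gadget $T$ have type $V$ or $\bar V$ and a reduced density matrix of full rank. Then $T=u\otimes T'$, where $u$ is a tensor on leg $1$ and one other leg.
\end{lemma}
\begin{proof}
For a set $S$ of legs, the reduced density matrix $\rho_S$ is a multiple of a projection. Let $\rk(S)$ be its rank. For $1\notin S$, the map $x\mapsto\tr_1((x^\T\otimes1)\rho_{1S})$, suitably normalized, satisfies (F3). Either it kills all traceless $x$, and $\rk(1S)=d\rk(S)$, or it is multiplicative, and $\rk(1S)=\rk(S)/d$. The second case holds when $S$ consists of all other legs. Choose $S$ minimal in the second case, and write $S=\{j\}\sqcup f$. Let $d_j$ be the dimension of leg $j$. Then
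\[
\frac{d\,\rk(f)}{d_j}=\frac{\rk(1f)}{d_j}\le\rk(1jf)=\frac{\rk(jf)}d\le\frac{d_j\rk(f)}d .
\]
Since $d_j\le d$, equality holds throughout. If $f$ is empty, then $\rk(1j)=1$ and we are done.

Suppose that $f$ is not empty. Then $\rk(1j)=d^2$ by minimality. Let $W$ and $W'$ be the ranges of $\rho_f$ and $\rho_{1jf}$; they have the same dimension. The inclusion of $W'$ is a four-legged gadget, and its reduced matrices on $(1,W)$ and on $(j,W)$ are scalar. Up to conjugating spaces, it is thus a unitary $U:V\otimes W\to V_j\otimes W'$ whose partial transpose in $W,W'$ is also unitary. Put $\alpha(x)=U(x\otimes1)U^*$. The map
\[
\hat U:\End V\otimes W'\to\End V_j\otimes W',\qquad x\otimes y\mapsto\alpha(x)y,
\]
is a composite of these two unitaries, and so it is unitary.

Apply (F3) to the normalized partial trace $X\mapsto\tr_{W'}\hat U(X\otimes1)\hat U^*$. We obtain a gadget algebra $\mathcal A$ on $\End V=V\otimes\bar V$. It consists of those $X$ for which $\hat U(X\otimes1)\hat U^*$ acts trivially on $W'$. Since $\alpha(1)=1$, it contains the rank-one projection onto the identity matrix. So some $b_i$ in Lemma~\ref{blocks} equals $1$, and hence all do. That is, $\mathcal A=\bigoplus_\gamma\End Y_\gamma$ for a decomposition $\End V=\bigoplus Y_\gamma$.

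On $Y_\gamma\otimes W'$ the map $\hat U$ is then a tensor product. So $\alpha(x)=\tilde x\otimes u_\gamma$ for $x\in Y_\gamma$, with a unitary $u_\gamma$ independent of $x$. For $x,x'\in Y_\gamma$ we get $\alpha(x^*x')\in\End V_j\otimes1$. But $\rk(1j)=d^2$ says that $\tr_{W'}\alpha$ takes only scalar values. So $x^*x'$ is a scalar, which forces $\dim Y_\gamma=1$. Then $\mathcal A$ is maximal abelian, contrary to hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tensor}]
We use induction on the largest dimension $d$, and then on the number of types of dimension $d$. The case $d=1$ is trivial. Let $V$ have dimension $d\ge2$. We remove $V$, introducing only types of smaller dimension.

\emph{Case 1: $V\otimes\bar V$ has a maximal abelian gadget algebra.} At each tensor, the number of $V$-legs minus the number of $\bar V$-legs is bounded, and these numbers sum to zero. So we can partition the tensors into groups of bounded size, each with sum zero. Treat each group as one tensor. Pair its $V$-legs with its $\bar V$-legs, and insert $\sum P_x$ on each pair. Each $P_x$ has rank one. Hence each term is a product of two-legged tensors on $V\otimes\bar V$ and a tensor with no leg of type $V$ or $\bar V$. A network of such terms is a product of traces and a network without $V$. The latter lies in a system of finite type by (F2). Induction and Lemma~\ref{labels} apply.

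\emph{Case 2: $V$ has a gadget algebra other than $\mathbb C$ and $\End V$.} If its center is nontrivial, insert the minimal central projections on all legs of type $V$ or $\bar V$. This replaces $V$ by their ranges, and we conclude by induction and Lemma~\ref{labels}.

Otherwise $V=V'\otimes V''$, and the algebra is $\End V'$. By the proof of Lemma~\ref{blocks}, the operator on $V\otimes V$ that exchanges the two factors $V'$ is a gadget. Split every $V$-leg in two. To see that the new system has finite type, let $X$ be one of its gadgets. Carry each $V'$-wire and each $V''$-wire of $X$ on a $V$-wire with an unused factor. At each original leg, use the exchange to collect the two used factors on one wire and the two unused factors on another. Join the latter wire to its counterpart in a conjugate copy of $X$. The result is an old gadget equal to $X\otimes\bar X$ times a pairing of the unused dangling factors. So there are finitely many $X$ up to scalars.

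\emph{Case 3: neither case applies.} While some leg of type $V$ or $\bar V$ has a reduced density matrix of smaller rank, replace its wire by the range of that matrix and compress both ends. Only finitely many ranges and tensors can arise, up to scalars. Afterwards Lemma~\ref{paired} applies to each remaining such leg. Split off the two-legged factors, which is allowed by (F2). The $V$-wires now run only between two-legged tensors. Contracting these paths leaves scalars and finitely many two-legged tensors on the other types.
\end{proof}

\section{Hadamard Matrices}\label{sec:had}

In this section we give the algorithms for the Hadamard factor. Let $H$ be an odd $R\times C$ Hadamard matrix of order $n$, symmetric in the one-sorted case. We often use two rules. Two parallel $H$-edges cancel. An unweighted vertex of degree two can be removed by merging its neighbors, at the cost of a factor $n$.

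\begin{theorem}\label{core}
Consider networks over $H$ and a finite set of odd vectors, not all zero. If these signatures have finitely many two-terminal gadgets up to scalars, then the networks can be evaluated in P-time.
\end{theorem}

We assume these hypotheses until Section~\ref{sec:euler}.

\begin{lemma}\label{allfinite}
For each sequence of terminals there are finitely many gadgets up to scalars. Every gadget is flat as an operator between two complementary intervals of its terminals.
\end{lemma}
\begin{proof}
Merging two adjacent terminals $x,y$ of a gadget $\psi$ multiplies its squared norm by $\tr A/\sum A$, where $A(x,y)=\sum\psi(x,y,\cdot)^2$. Summing over an even terminal multiplies it by $\sum\rho/\tr\rho$, where $\rho(x,x')=\sum\psi(x,\cdot)\psi(x',\cdot)$. Both $A$ and $\rho$ are two-terminal gadgets, obtained by gluing $\psi$ to its mirror image. So these factors lie in a fixed finite set.

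If $\psi$ and $\varphi$ have $k$ terminals, then $\langle\psi,\varphi\rangle$ is obtained from $\psi$ and the mirror image of $\varphi$ by $2k$ such steps. So finitely many angles occur between gadgets, and by compactness there are finitely many lines. Flatness follows as in (F1).
\end{proof}

\subsection{A Crossing}

Among the nonzero odd one-terminal gadgets on $R$, choose $w$ with minimal support $U$. It is flat, so we scale it to have $|w|=1$ on $U$. By minimality, every even one-terminal gadget on $R$ has constant modulus on $U$.

A \emph{box} is a gadget with even terminals $u_1,a_1,\dots,u_k,a_k$ of sort $R$, in this order, with the $u_i$ restricted to $U$. We draw it with $k$ strings. The strings carry the labels $a_i$, and the regions between them carry the labels $u_i$. Joining boxes by noncrossing strings, and summing over inner strings and regions, gives a box. A closed string has value $\delta=n|U|$. Let $\psi^\rev$ denote the mirror image of $\psi$.

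Let $\HH_k$ have the orthonormal basis $(u_0,a_1,u_1,\dots,a_k,u_k)$. A box with $k$ strings below and $l$ above is an operator $\HH_k\to\HH_l$ that preserves the two outer labels. The symbol $\otimes$ denotes juxtaposition with matching labels. A \emph{state} is a box with all its strings on top. It gives a vector for each outer label $u\in U$, and the norm of this vector is independent of $u$. Let $\eta$ be the all-ones state with one string. By Lemma~\ref{allfinite},
\begin{equation}\label{pd}
\text{every box that is a positive definite operator on $\HH_1$ is a scalar.}
\end{equation}

\begin{lemma}\label{unit}
Assume \eqref{pd}. Let a box $T$ be a contraction on $\HH_2$ such that $T(\eta\otimes v)=v\otimes\eta$ and $T(v\otimes\eta)=\eta\otimes v$ for all $v$. Then $T$ is orthogonal.
\end{lemma}
\begin{proof}
The operator $Q=T^\T T$ satisfies $0\le Q\le1$ and fixes all $v\otimes\eta$ and $\eta\otimes v$. By the first property, its partial trace over the right string is positive definite, and hence scalar. By the second, the scalar is $\delta$. So $\tr Q=\dim\HH_2$, and $Q=1$.
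\end{proof}

Let $c$ be $n^{-4}$ times the grid with $2\times2$ cells, with $w$ on its four corners. The corners are its regions and the midpoints of the sides are its strings. It is invariant under rotations and reflections.

\begin{lemma}\label{crossing}
The box $c$ is orthogonal on $\HH_2$, and $c(\eta\otimes v)=v\otimes\eta$. Joining two adjacent strings of $c$, which we call a \emph{curl}, gives the identity.
\end{lemma}
\begin{proof}
Cap the left string with $\eta$. Then $(0,1)$ has degree two and the two left corners coincide. The two rules merge, in turn, the two left stars, the terminals $(1,0)$ and $(1,2)$, the two right stars, and the two right corners. The terminal $(2,1)$ is left isolated, and the factors $w$ cancel in pairs. This proves the formula with $\eta$. Since $c$ is a compression of an orthogonal matrix, Lemma~\ref{unit} shows that it is orthogonal.

For the curl, identify $(1,2)$ with $(2,1)$ and $(0,2)$ with $(2,0)$. The upper right star then moves $w$ from $(2,2)$ to the center. The vertex $(1,2)$ merges the two off-diagonal stars, which in turn merge $(0,1)$ with $(1,0)$. The last star moves $w$ from the center to $(0,0)$, where it cancels the $w$ of that corner.
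\end{proof}

We draw $c$ as a crossing. Since $c^2=1$, the second Reidemeister move holds, and strings can be pulled across cups, caps and $\eta$. Write $c_{k,l}:\HH_k\otimes\HH_l\to\HH_l\otimes\HH_k$ for the crossing of $k$ parallel strings with $l$ others. For a box $T$, let $L(T)$ be $\delta^{-1}$ times $T$ encircled by a closed string that crosses all its strings. If $T$ is an operator on $\HH_k$, then $L(T)$ is the normalized left partial trace of
\[
N_T=c_{k,1}(T\otimes1)c_{k,1}^{-1}.
\]
We say that $T$ \emph{slides} on a subspace if $N_T(v\otimes\xi)=v\otimes T\xi$ for all $v$ and all $\xi$ in the subspace.

\begin{lemma}\label{slide}
Let $T$ be a contraction. On the subspace where $L(T)$ is isometric, $T$ equals $L(T)$ and slides. Under \eqref{pd}, $c$ slides everywhere, so the third Reidemeister move holds.
\end{lemma}
\begin{proof}
The vector $L(T)\xi$ is an average of the $\delta$ diagonal components of $N_T(v\otimes\xi)$, each of norm at most $\|\xi\|$. If it has norm $\|\xi\|$, strict convexity gives $N_T(v\otimes\xi)=v\otimes L(T)\xi$ for all $v$. Taking $v=\eta$ gives $L(T)\xi=T\xi$. Finally, $L(c)$ satisfies the hypotheses of Lemma~\ref{unit}, because the encircling string can be pulled across $\eta$. So $L(c)$ is orthogonal.
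\end{proof}

\subsection{Inserting Loops in Faces}

We next need a way to change the legs used by a network. It applies both to boxes and to gadgets without region labels. A \emph{bundle} is a sequence of adjacent legs. In each application certain legs are called \emph{good}.

\begin{lemma}\label{loops}
Let $Y$ and $Z$ be bundles. Let $\iota$ be a gadget from $ZYZ$ to good legs, such that closing the right copy of $Z$ in $\iota^\T\iota$ gives a nonzero multiple of the identity. Then connected plane networks over a finite set of gadgets, with $Y$ on every edge, reduce in P-time to connected plane networks over a finite set of gadgets with only good legs. The new gadgets are built from the old ones, $\iota$, all-ones vectors and their mirror images.
\end{lemma}
\begin{proof}
Run a closed loop of $Z$ along the boundary of each face, so that each edge carries $ZYZ$. Choose a rooted spanning tree of the dual graph. On each edge crossed by this tree insert $\iota^\T\iota$, with the child face on its right side. Removing the loops from the leaves upward shows that the value has been multiplied by a known nonzero constant. Absorb $\iota$ and $\iota^\T$ into the two ends of each such edge, which then has good legs.

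The other edges form a spanning tree of the network. There are finitely many gadget projections $q$ on $ZYZ$. For each one that is the range projection of a gadget from good legs, built as in the statement, fix such a gadget $T_q$ with at least one good leg. (An all-ones leg can always be added.) By flatness, $q$ is a multiple of $T_qT_q^\T$.

Process the tree from its leaves. At a leaf, all legs are good except the bundle leading to the parent. If the tensor there is zero, so is the value. Otherwise its range projection on that bundle is some such $q$, and inserting $q$ on the edge changes nothing. Absorb $T_q^\T$ into the leaf and $T_q$ into the parent. Each step is a computation of bounded size.
\end{proof}

Consider an input network, which we may take to be connected. Split each vertex into a chain of equalities of degree at most four, with its odd vectors as pendant tensors. Write the identity on each $C$-leg as $H^\T H/n$. We obtain a plane network over finitely many gadgets, all of whose legs are odd and of sort $R$.

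Let $Y=Z$ be one such leg, and call even $R$-legs good. Let $P$ be $1/n$ times the star. Define $\iota$ from odd legs $(a,y,b)$ to even legs $(a,z,b)$ by the entry $P(a,y,b,z)\,w(z)$. The parity rule holds at $a$, $b$ and $z$. Moreover
\[
\sum_{b,z}w(z)^2P(a,y,b,z)P(a,y',b,z)=|U|\,[y=y'] .
\]
So Lemma~\ref{loops} gives a network with even legs only. Put a region label in each face, which multiplies the value by a power of $|U|$. We now have a closed network of boxes from a finite set. View these boxes and their mirror images as states $\psi_1,\dots,\psi_s$, omitting zero ones and scaling each to norm $1$.

\subsection{Transparent Bundles}

For a state $\psi$ of norm $1$ with $m$ strings, define an operator on $\HH_k$ by
\[
\Phi_\psi\,\xi=(\psi^\T\otimes1)\,c_{k,m}(\xi\otimes\psi).
\]
It is a box, it is a contraction, and it fixes $\eta^{\otimes k}$. By flatness it is a partial isometry. For $\xi$ in its initial space we have $c_{k,m}(\xi\otimes\psi)=\psi\otimes\Phi_\psi\xi$. In words, the bundle can be pulled across $\psi$ at the cost of applying $\Phi_\psi$. Directly from the diagrams,
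\[
\Phi_{\psi\otimes\psi'}=\Phi_{\psi'}\Phi_\psi,\qquad
\Phi_{\psi^\rev}=\Phi_\psi^\T,\qquad
\Phi_{\hat\psi}=L(\Phi_\psi),
\]
where $\hat\psi$ is $\psi$ placed inside a cup and normalized.

The initial projection $\Pi=\Phi_{\psi\otimes\psi^\rev}$ slides everywhere. Indeed, $L(\Pi)$ is a positive semidefinite partial isometry, so it is a projection. It is at most $\Pi$ by Lemma~\ref{slide}, and it has the same trace. So $L(\Pi)=\Pi$, and the projection $N_\Pi$ equals $1\otimes\Pi$ by Lemma~\ref{slide} and a comparison of ranks. It follows that $\Pi$ commutes with every $\Phi_{\psi'}$.

Put $\Theta=\bigotimes_i(\hat\psi_i\otimes\hat\psi_i^\rev)$, and let $p_k$ be $\Phi_\Theta$ on $\HH_k$. This is the product of the commuting initial projections of the $L(\Phi_{\psi_i})$. It slides everywhere. It is invariant under a half turn, which takes $\Phi_\Theta$ to $\Phi_{\Theta^\rev}$. By Lemma~\ref{slide}, each $\Phi_{\psi_i}$ restricts to an orthogonal operator $\nu_i$ on the range of $p_k$, and slides there. Since it slides, it commutes there with the other $\nu_j$.

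Give a diagram built from the $\psi_i$, $c$ and $\eta$ the \emph{degree} $\prod\nu_i$, with one factor for each occurrence of $\psi_i$. Mirror images have inverse degrees, so $p_k$ has degree $1$. We have shown:
\begin{equation}\label{pull}
\text{the range of $p_k$ can be pulled across any such diagram, at the cost of applying its degree.}
\end{equation}

\begin{lemma}\label{index}
For some $m$, closing the last $m$ strings of $p_{2m+1}$ gives a nonzero scalar operator.
\end{lemma}
\begin{proof}
Let $t_k$ be the normalized trace of $p_k$. Closing the bundle around $\Theta$ shows that $t_k=\langle\Theta,L^k\Theta\rangle/\langle\Theta,\Theta\rangle$. By Lemma~\ref{allfinite}, $L^{2m'}\Theta=\lambda L^{2m}\Theta$ for some $m'>m\geq1$. The operator $L$ is self-adjoint and fixes every state made of cups. One such state has positive inner product with $\Theta$, namely the one pairing each $\hat\psi_i$ with its mirror image. Hence $\lambda=1$ and $t_{2m'}=t_{2m}$.

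Let $q_k$ be the normalized partial trace of $p_{k+m}$ over its last $m$ strings. Since $p_{2m}$ fixes $m$ nested cups, $q_m$ is positive definite. By flatness it is the scalar $t_{2m}>0$. For $k\ge m$ we have $q_k(\eta^{\otimes(k-m)}\otimes\xi)=\eta^{\otimes(k-m)}\otimes q_m\xi$. So $q_k$ is $t_{2m}$ times a projection, and its normalized trace is $t_{k+m}$. For $k=2m'-m$ the projection is therefore the identity. Restricting all but the last $m+1$ strings to $\eta$ shows that $q_{m+1}$ is the scalar $t_{2m}$.
\end{proof}

\subsection{Leaving the Plane}

We use the following form of the Doplicher--Roberts theorem \cite{DR}; see also \cite[Appendix B]{HM}. A symmetric tensor $C^*$-category with conjugates and with $\End(\mathbf 1)=\mathbb C$ admits a $*$-preserving symmetric tensor functor to $\mathbb Z_2$-graded Hilbert spaces of finite dimension, with their signed exchange. Direct sums and subobjects may be adjoined freely before applying it.

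\begin{proof}[Proof of Theorem~\ref{core}]
Let $E$ be the range of $p_{2m+1}$, with $m$ from Lemma~\ref{index}. Apply Lemma~\ref{loops} with $Y$ one string, $Z$ a bundle of $m$ strings and $\iota=p_{2m+1}$. Now all legs of the network are copies of $E$. The degrees are orthogonal boxes on $E$, so they form a finite abelian group.

\emph{Making all degrees trivial.} For each degree $g$ of a nonzero state with at least one leg, all of them $E$-legs, fix such a state $\varphi_g$ of norm $1$. Choose a spanning tree of the network, rooted on the outer face, and process it from the leaves. If a leaf has degree $g$, insert the closed diagram $\langle\varphi_g,\varphi_g\rangle=1$ alongside the edge to its parent. Absorb $\varphi_g^\rev$ into the leaf and $\varphi_g$ into the parent. At the root, of degree $g$ say, attach $\varphi_g^\rev$ with its legs dangling.

Every box now has degree $1$. The whole diagram is $\varphi_g^\rev$ times the required value, as a function of the outer label. It is determined by its inner products with a fixed basis of the span of the states of degree $1$ with the same legs. So it suffices to evaluate closed networks over a finite set of boxes of degree $1$ with $E$-legs, at a given outer label $u_0$.

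\emph{The category.} Take as objects the powers $E^{\otimes k}$, and as morphisms the complex spans of the diagrams of degree $1$. This is a tensor $C^*$-category, in which cups make $E$ its own conjugate. The crossing of two copies of $E$ is a unitary involution. By \eqref{pull} it is natural, so it is a symmetry. The algebra $\End(\mathbf1)$ consists of functions on $U$ and, by \eqref{pull}, commutes with all morphisms. Multiply every morphism by its minimal idempotent that contains $u_0$. Then $\End(\mathbf1)=\mathbb C$, and the value of a closed diagram is its value at $u_0$. Let $F$ be the functor given by the Doplicher--Roberts theorem.

By the Reidemeister moves and Lemma~\ref{crossing}, a curl on $E$ is the identity. Let $X$ be the matrix of the image of the cup. The image of the curl is the parity operator times $XX^*$. So $F(E)$ is purely even and $X$ is unitary. The zigzag identity gives $X\bar X=1$, so $X$ is symmetric, and in a suitable orthonormal basis $X=I$. In this basis, $F$ turns strings into ordinary wires, crossings into exchanges of wires, and mirror images into complex conjugates.

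\emph{The algorithm.} The images of our boxes, their mirror images and the cup form a tensor system. Every gadget of this system, planar or not, is the image of a diagram. By Lemma~\ref{allfinite} the system has finite type. Its closed networks have the required values.

It remains to make the entries algebraic. The values of all closed networks are real algebraic numbers. Prescribing them imposes polynomial equations, with real algebraic coefficients, on the real and imaginary parts of the entries. By Hilbert's basis theorem finitely many of the equations suffice, so they have a real algebraic solution. This solution also has finite type, since parallelism of gadgets is determined by their inner products. Theorem~\ref{tensor} completes the proof.
\end{proof}

\subsection{Eulerian Inputs}\label{sec:euler}

We now drop the hypotheses of Theorem~\ref{core} and consider inputs in which all degrees are even.

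\begin{lemma}\label{bipeuler}
For every Hadamard matrix, two-sorted networks on planar bipartite Eulerian graphs can be evaluated in P-time.
\end{lemma}
\begin{proof}
A simple planar bipartite graph has a vertex of degree at most three. So there is always a double edge, a vertex of degree two or an isolated vertex. Removing it by the two rules keeps the graph planar, bipartite and Eulerian.
\end{proof}

Let $H$ be symmetric. We use strings without region labels, so $\delta=n$, and we take as crossing the four-cycle
\begin{equation}\label{fourcycle}
c(j,x,k,y)=H_{jx}H_{xk}H_{ky}H_{yj}/n .
\end{equation}
It is orthogonal and invariant under rotations and reflections. By orthogonality of the rows of $H$, a string can be pulled across an equality vertex of any degree, including $\eta$. The proofs of Lemmas~\ref{unit} and~\ref{slide} apply unchanged. So \eqref{pd} implies the third Reidemeister move for this crossing.

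\begin{lemma}\label{symeuler}
If \eqref{fourcycle} satisfies the third Reidemeister move, then $Z_H$ can be computed in P-time on planar Eulerian graphs.
\end{lemma}
\begin{proof}
Let $e(x)=H_{xx}$, and let $\vartheta$ be the curl, so $\vartheta=H\circ(H\operatorname{diag}(e)H)/n$. The second and third moves show that $\vartheta^2=1$, and that a curl on two parallel strings is $\vartheta\otimes\vartheta$. Pulling a curl through an equality vertex then shows that $\vartheta$ is an automorphism of the algebra $\mathbb R^R$. So it is a permutation.

Hence $H\operatorname{diag}(e)H/n$ is a signed permutation, and $H_{\vartheta j,y}=H_{j,\vartheta j}\,e(y)H_{jy}$. This has two consequences. First, $\sum_xe(x)c(j,x,k,y)=\vartheta(j,k)e(y)$, so a string can be pulled across $e$ at the cost of one $\vartheta$. Second, expanding $H_{\vartheta j,\vartheta y}$ in two ways gives $\vartheta e=\pm e$.

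Color the faces of the input black and white. The product of the edges around a black face is $1$, a factor $e$, or a product of triangles, because doubled chords cancel. A triangle is $H_{xk}H_{ky}H_{yx}=n\,e(x)\,c(x,x,k,y)$. So $Z_H$ is the value of a drawing, with crossings, of a ribbon graph whose vertices are equalities, some of them marked by $e$. We allow marks $\vartheta$ on edges.

The following operations have a known effect on the value. A mark $\vartheta$ moves along an edge, or through a vertex onto all its other edges. Equal marks cancel in pairs. An uncrossed, unmarked edge between distinct vertices can be contracted or created. Finally, an edge can be redrawn with its ends fixed, as in the detour move of \cite{Kau}. It then acquires $\vartheta$ once for each change by one in its rotation number, and once for each marked vertex that it sweeps over. These numbers are easily read off from the old and new routes.

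Contract a spanning forest, so that each component has one vertex. A slide of one loop along another consists of creating an edge, redrawing and contracting. By the classification of orientable surfaces, polynomially many slides arrange the loops at each vertex in consecutive blocks, each a single loop or an interlaced pair. Draw the components and their blocks apart from each other. Each block then contributes one of finitely many vectors at its vertex, and each component is a single sum over $R$.
\end{proof}

\section{Proof of the Dichotomy}

In this section we assemble the classification. For a connected input, $Z_M$ is the sum of the partition functions of the connected components of $M$. By rooting, each of these reduces to $\PlGH(M)$. So Theorem~\ref{main} follows from the next statement. For a bipartite component, the sorts $R$ and $C$ are its two sides, and the edge matrix is its off-diagonal block. A connected input then contributes one network for each of its two-colorings. Otherwise we work with one sort.

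\begin{theorem}\label{class}
Let $M\neq0$ be a connected real symmetric algebraic matrix. Then $\PlGH(M)$ is \#P-hard unless the following holds, in which case it is P-time computable.

After merging proportional rows, rescaling and switching, the edge matrix is $H\otimes A_1\otimes\dots\otimes A_d$. Here $H$ is Hadamard and each $A_i$ has the form $\left[\begin{smallmatrix}a&b\\b&\pm a\end{smallmatrix}\right]$. Let $\mu_k$ be the weight vector that this produces at a vertex of degree $k$, on either side. It is constant for even $k$. For odd $k$ it is $w_k\otimes\chi_k$, with $w_k$ flat and $\chi_k$ a product of coordinates. Moreover, one of the following holds:
\begin{enumerate}
\item[(i)] all $w_k$ vanish and $M$ is bipartite;
\item[(ii)] all $w_k$ vanish, $M$ is not bipartite, and \eqref{fourcycle} satisfies the third Reidemeister move;
\item[(iii)] some $w_k$ is nonzero, all $A_i$ have the sign $+$, and $H$ and the $w_k$ have finitely many two-terminal planar gadgets up to scalars.
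\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that $\PlGH(M)$ is not \#P-hard. By rooting, the edge matrix and the all-ones vectors, all declared odd, form a soft set. Theorem~\ref{nonneg}, applied to $M^{\circ2}$, shows that the edge matrix has no zero entry. Its modulus is $a(r)K_0(r,c)b(c)$ for a kernel $K_0$. Divide by $a$ and $b$ and take the twin quotient. This is a reduced ensemble. On a twin class with signs $s_r$, the weight of a vertex of degree $k$ is
\[
\mu_k=\sum_r\big(s_ra(r)\big)^k,
\]
and similarly on $C$. The vector $\mu_k$ is available, with the parity of $k$.

Lemma~\ref{vectors}, Theorem~\ref{structure} and Lemma~\ref{rigid} now give the stated forms of the edge matrix and of the $\mu_k$. Keep the entries of largest modulus in $S\circ K$, and restrict to the component $\sigma=\tau=(1,\dots,1)$. By Lemma~\ref{smaller}(b), $H$ and the $w_k$ generate an ensemble.

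If some $w_k$ is nonzero, Theorems~\ref{structure} and~\ref{finite} give (iii). If all vanish and $M$ is bipartite, we have (i). In the remaining case the ensemble is one-sorted. If it has a kernel with at least one coordinate, Theorem~\ref{structure} splits factors $H_2$ off $H$. We count these among the $A_i$ and repeat with the smaller Hadamard matrix. Eventually every available kernel is trivial. By Lemma~\ref{neighbor}, no row then has a neighbor. If $Q$ is an available positive definite matrix, the powers $Q^t\to I$ show that $\log Q$ is diagonal. So $Q$ is scalar by Lemma~\ref{vectors}. This is \eqref{pd}, and (ii) follows.

Conversely, suppose that the conditions hold. The $\mu_k$ can be computed from the formula above, and the value factors over the tensor product. In cases (i) and (ii) only Eulerian inputs contribute. The factor $H$ is evaluated by Lemma~\ref{bipeuler}, Lemma~\ref{symeuler} or Theorem~\ref{core}. The last applies because there are finitely many flat vectors up to scalars.

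A factor $A_i$ with the sign $+$ is a planar Ising model with a product of spins inserted. An odd product gives $0$. On a connected graph, an even product only changes the signs of some couplings. The FKT algorithm therefore applies. A factor with the sign $-$ occurs only with Eulerian inputs, and
\[
\begin{bmatrix}a&b\\b&-a\end{bmatrix}
=\begin{bmatrix}1&0\\0&\mathrm i\end{bmatrix}
\begin{bmatrix}a&-\mathrm ib\\-\mathrm ib&a\end{bmatrix}
\begin{bmatrix}1&0\\0&\mathrm i\end{bmatrix}.
\]
At a vertex of even degree the diagonal factors combine to $1$ or to the spin. So this is again an Ising model with inserted spins, and FKT evaluates it.
\end{proof}

\end{document}
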